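\documentclass[10pt]{amsart}
\usepackage[australian]{babel}
\usepackage[letterpaper,top=3.25cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsthm,amsmath,amssymb,mathtools,enumerate}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\avg}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\artanh}{artanh}

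\title[Compact non-K\"ahler shrinking Ricci solitons]
{Compact non-K\"ahler gradient shrinking Ricci solitons in every dimension at least six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E20; Secondary 53C25, 47H11}
\keywords{Ricci soliton, cohomogeneity one, warped product, fixed-point index}

\begin{document}

\begin{abstract}
For every compact Einstein manifold $N$ of positive scalar curvature, we construct a non-Einstein gradient shrinking Ricci soliton on $(\CP^2\#\overline{\CP}{}^2)\times N$ whose local holonomy is the full special orthogonal group. Compact simply-connected Ricci solitons that are non-Einstein, nowhere locally K\"ahler and locally irreducible therefore exist in every dimension $n\ge6$. The proof combines a priori estimates with a degree argument and uses no numerical computation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
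\tableofcontents

\section{Introduction}\label{sec:introduction}

A Riemannian metric $g$ is a \emph{gradient shrinking Ricci soliton} if
\begin{equation}\label{eq:soliton}
  \Ric_g+\Hess_g u=\lambda g
\end{equation}
for a constant $\lambda>0$ and a smooth function $u$, called the \emph{soliton potential}. Such metrics generate self-similar solutions of the Ricci flow. Every compact non-Einstein Ricci soliton is of this type \cite{Perelman}, and there are none in dimension three or less \cite{Ivey}.

The classical compact non-Einstein examples are K\"ahler \cite{Koiso,Cao,WangZhu,DancerWang}. A question of Tian and Cao \cite[Question~9.1]{Derdzinski} asks for a compact non-Einstein example that is \emph{nowhere locally K\"ahler} and \emph{locally irreducible}: no nonempty open subset should be K\"ahler or split as a Riemannian product. Buttsworth and Wood \cite{ButtsworthWood} recently answered it with one example, on the eight-manifold $\mathsf{SU}(3)\times_{\mathsf T^2}\CP^1$. Their proof is computer-assisted, and we know of no other example. We answer the question in every dimension from six onwards. Let
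\[
  \Sigma=\CP^2\#\overline{\CP}{}^2,
\]
with its cohomogeneity one action of $\mathsf U(2)$.

\begin{maintheorem}
Let $(N,g_N)$ be any compact connected Einstein manifold of dimension $m\ge2$ with positive scalar curvature. Then $M=\Sigma\times N$ carries a smooth gradient shrinking Ricci soliton
\[
  g=g_\Sigma+f^2g_N,
\]
where the metric $g_\Sigma$ and the function $f$ on $\Sigma$ are $\mathsf U(2)$-invariant, with the following properties. The metric $g$ is not Einstein, and every nonempty connected open subset has restricted holonomy group $\mathsf{SO}(m+4)$. In particular, $g$ is nowhere locally K\"ahler and locally irreducible.
\end{maintheorem}

\begin{corollary}\label{cor:dimensions}
For every $n\ge6$, there is a compact simply-connected $n$-manifold with a cohomogeneity one gradient shrinking Ricci soliton that is non-Einstein, nowhere locally K\"ahler and locally irreducible. For $n\ge7$, the manifold can be chosen to admit no K\"ahler metric. For $n=9$ and for each $n\ge11$, solitons with these three properties exist on compact simply-connected $n$-manifolds of infinitely many homotopy types.
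\end{corollary}

We do not settle dimensions four and five. In dimension four, a folklore conjecture predicts that there are no examples. See Deng and Wang \cite{DengWang}, who prove that cohomogeneity one shrinkers on $S^4$ and $S^2\times S^2$ are Einstein.

Three known solitons have the form in the Main Theorem. Two are the Riemannian products of $N$ with Page's Einstein metric \cite{Page} and with the Koiso--Cao soliton \cite{Koiso,Cao}. The third is the warped product Einstein metric of L\"u, Page and Pope \cite{LuPagePope}. Wink \cite{Wink} used the same ansatz to construct complete noncompact solitons. It involves three metric functions, whereas the numerical searches of Dancer, Hall and Wang \cite[\S5]{DancerHallWang} involve two. By contrast with our result, compact shrinking warped products over a two-dimensional base are Riemannian products \cite{Carson}.

The ansatz reduces \eqref{eq:soliton} to a singular boundary value problem for ordinary differential equations (Section~\ref{sec:geometry}). The Hopf fibration enters through a single number $k=2$. We let $k$ vary in $[2,\infty)$, where large values correspond to weak twisting. The difficulty is to keep a topological argument from returning one of the three known solutions.

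The potential of a compact non-Einstein soliton is, up to a constant, an eigenfunction of the drift Laplacian with eigenvalue $2\lambda$. The same eigenvalue gives rise to infinitesimal soliton deformations \cite{Kroncke}, and the differentiated eigenvalue equation is the main tool in \cite{DengWang}. We add to the problem the requirement that $2\lambda$ be the first invariant eigenvalue. We also impose strict inequalities, one of which says that $f$ is increasing and so excludes products. We call the resulting solutions \emph{admissible} (Section~\ref{sec:bvp}).

In Section~\ref{sec:estimates} we show that admissible solutions form a compact set when $k$ is bounded. In particular, they cannot approach the Koiso--Cao product, because a third moment of the Koiso--Cao soliton is nonzero. This moment changes sign when the orbit interval is reversed. In Section~\ref{sec:degree} we use the change of sign to show that the admissible solutions have total index one for large $k$, and hence for $k=2$. Topological counts have been used for cohomogeneity one Einstein metrics by B\"ohm \cite{Bohm} and by Nienhaus and Wink \cite{NienhausWink}. Finally, Section~\ref{sec:identification} shows that an admissible Einstein solution would be a L\"u--Page--Pope metric, and that those metrics fail the eigenvalue condition.

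\subsection*{AI disclosure}
The arguments and text of this paper were produced by an AI model. No step relies on a machine computation.

\section{Geometric preliminaries}\label{sec:geometry}

We describe the metrics and derive the soliton equations, using the coordinate in which the Koiso--Cao and Dancer--Wang solitons are explicit \cite[\S4]{DancerWang}.

\subsection{Invariant metrics and smoothness at the singular orbits}

Let $\theta$ be the $\mathsf U(2)$-invariant connection form of the Hopf fibration $S^3\to S^2$, with integral $2\pi$ over each fibre. Let $\check g$ be the round metric on $S^2$ with area form $d\theta$. It has area $2\pi$ and Gauss curvature $k=2$. For $I=[x_-,x_+]$, collapsing the Hopf fibres at both ends of $I\times S^3$ gives $\Sigma$. Write $\Ric_{g_N}=\kappa g_N$, and consider
\begin{equation}\label{eq:metric}
  g=\frac{dx^2}{H(x)}+H(x)\theta^2+b(x)\check g+f(x)^2g_N,\qquad u=u(x).
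\end{equation}
Primes denote derivatives in $x$, and $t$ is arc length, so that $\partial_t=\sqrt H\,\partial_x$. We require
\begin{equation}\label{eq:boundary}
\begin{gathered}
  H,b,f,u\in C^\infty(I),\qquad b,f>0\ \text{on }I,\qquad H>0\ \text{on }(x_-,x_+),\\
  H(x_\pm)=0,\qquad H'(x_\pm)=\mp2.
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:smooth}
Under \eqref{eq:boundary}, the pair $(g,u)$ extends smoothly to $M=\Sigma\times N$.
\end{proposition}

\begin{proof}
Measure $t$ from $x_-$. Then $x(t)$ solves $\partial_t^2x=H'(x)/2$ with $\partial_tx(0)=0$, so it extends to a smooth even function. Thus $b,f,u$ are even in $t$, while $\sqrt H=\partial_tx$ is odd with derivative one at $t=0$. These are the standard conditions for smooth collapse of a circle of period $2\pi$; see \cite{VerdianiZiller} or \cite[\S4]{DancerWang}. The other end is identical.
\end{proof}

\subsection{The soliton equation}

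The shape operator $L$ of a level set of $x$ has eigenvalues
\[
  L_0=\partial_t\log\sqrt H,\qquad L_1=\partial_t\log\sqrt b,\qquad L_2=\partial_t\log f,
\]
with multiplicities $1,2,m$. The level set is the product of a Berger sphere and $N$, and its corresponding Ricci eigenvalues are
\[
  R_0=\frac H{2b^2},\qquad R_1=\frac kb-\frac H{2b^2},\qquad R_2=\frac\kappa{f^2}.
\]
Set $\xi=\tr L-\partial_tu$. The mixed components of \eqref{eq:soliton} vanish identically, and by \cite[\S1]{DancerWang} the remaining components are
\begin{equation}\label{eq:shape}
  \partial_tL_i=-\xi L_i+R_i-\lambda\quad(i=0,1,2),\qquad \partial_t\xi=-\lambda-\tr(L^2).
\end{equation}
We use the following notation throughout:
\begin{equation}\label{eq:notation}
\begin{gathered}
  v=e^{-\varphi}=bf^me^{-u},\qquad W=vH^2,\qquad P=\frac{(vH)'}v=H'-H\varphi',\\
  a=b',\qquad q=\frac{b'}b,\qquad p=\frac{f'}f,\qquad
  A=\frac{1-a^2}{2b^2},\qquad B=mp^2,\qquad D=B-A.
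\end{gathered}
\end{equation}
Thus $P(x_\pm)=\mp2$, $W'/W=(H'+P)/H$ and $\xi=\partial_t\log(v\sqrt H)$. On functions of $x$, the drift Laplacian is
\[
  \cL\psi=\partial_t^2\psi+\xi\,\partial_t\psi=\frac{(vH\psi')'}v=H\psi''+P\psi'.
\]

\begin{proposition}\label{prop:ode}
The equations \eqref{eq:shape} are equivalent to
\begin{align}
  (vH')'&=v\,(H/b^2-2\lambda),\label{eq:H}\\
  (vHq)'&=v\,(2k/b-H/b^2-2\lambda),\label{eq:b}\\
  (vHp)'&=v\,(\kappa/f^2-\lambda),\label{eq:f}\\
  \varphi''&=D+1/b^2.\label{eq:phi}
\end{align}
\end{proposition}

\begin{proof}
The equations for $L_0,L_1,L_2$ prescribe $\cL\log H$, $\cL\log b$ and $\cL\log f$, and are \eqref{eq:H}--\eqref{eq:f}. Since $\xi=L_0-\partial_t\varphi$, the difference of the equations for $L_0$ and $\xi$ is
\[
  \partial_t^2\varphi-L_0\partial_t\varphi=2L_1^2+mL_2^2+R_0.
\]
The left side is $H\varphi''$, and the right side is $H(D+1/b^2)$.
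\end{proof}

\section{The singular boundary value problem}\label{sec:bvp}

Fix $m\ge2$, and let $k\ge2$ be real. A \emph{solution with parameter $k$} is a collection $(H,b,f,u)$ satisfying \eqref{eq:boundary} and \eqref{eq:H}--\eqref{eq:phi} for some $\lambda,\kappa>0$. We may translate $x$, add a constant to $u$, and multiply $f^2$ and $\kappa$ by a common positive constant. We may also replace $(x,H,b,f^2,\lambda)$ by $(cx,cH,cb,cf^2,\lambda/c)$ with $c>0$. None of these operations changes $k$. A solution is \emph{centred} if $I=[-1,1]$, $f(0)=1$ and $\varphi(0)=0$.

\subsection{The differentiated equations}

Define
\[
  \mu=\frac{b''}b+A,\qquad \nu=\frac{f''}f,\qquad Y=u'=\varphi'+q+mp.
\]
The functions $\mu$ and $\nu$ vanish for the explicit solutions mentioned in the introduction. The definitions give
\begin{equation}\label{eq:kinematic}
\begin{gathered}
  a'=b(\mu-A),\qquad (bA)'=-a\mu,\qquad b^{-2}=q^2+2A,\\
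  q'=\mu-A-q^2,\qquad A'=-q(\mu+A),\qquad p'=\nu-p^2.
\end{gathered}
\end{equation}
Hence \eqref{eq:phi} implies $Y'=\mu+m\nu$.

\begin{lemma}\label{lem:differentiated}
Assume \eqref{eq:boundary} and \eqref{eq:phi}. Then \eqref{eq:H} is equivalent to
\begin{equation}\label{eq:P}
  P'=-2\lambda-HD.
\end{equation}
If this holds, then \eqref{eq:b} and \eqref{eq:f} hold for some real constants $k,\kappa$ if and only if
\begin{align}
  (W\mu)'&=W(Dq-A\varphi'),\label{eq:mu}\\
  (W\nu)'&=Wp\,(D+p\varphi').\label{eq:nu}
\end{align}
In that case
\begin{equation}\label{eq:constants}
  k=\lambda b(x_\pm)\mp a(x_\pm),\qquad \kappa=f(x_-)^2\bigl(\lambda+2p(x_-)\bigr),
\end{equation}
and
\begin{equation}\label{eq:Y}
  (WY')'=WDY.
\end{equation}
\end{lemma}

\begin{proof}
The first assertion follows from $P'=(vH')'/v-H\varphi''$. Next, regard \eqref{eq:b} and \eqref{eq:f} as definitions of functions $k(x)$ and $\kappa(x)$:
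\[
  2k=Hb(\mu+A)+Pa+2\lambda b,\qquad \kappa=H(ff''-f'^2)+Pff'+\lambda f^2.
\]
Differentiate, using \eqref{eq:kinematic}, \eqref{eq:P} and $ff'''-f'f''=f^2\nu'$. The result is
\[
  2k'=Hb\Bigl(\mu'+\frac{W'}W\mu+A\varphi'-Dq\Bigr),\qquad
  \kappa'=Hf^2\Bigl(\nu'+\frac{W'}W\nu-p^2\varphi'-Dp\Bigr).
\]
This proves the equivalence, and evaluation at $x_\pm$ gives \eqref{eq:constants}. Adding $m$ times \eqref{eq:nu} to \eqref{eq:mu} gives \eqref{eq:Y}.
\end{proof}

The weight $W$ has double zeros at the endpoints. On $I=[-1,1]$, we invert the resulting singular operator by setting
\[
  \avg\psi=\frac{\int_{-1}^1W\psi}{\int_{-1}^1W},\qquad
  \cR[\psi](x)=\frac1{W(x)}\int_{-1}^xW\,(\psi-\avg\psi).
\]
Integrals are with respect to $dx$ unless stated otherwise.

\begin{lemma}\label{lem:singular}
Let $W=(1-x^2)^2W_1$, where $W_1\in C^{j+1}([-1,1])$ is positive and $j\ge0$.
\begin{enumerate}[\upshape(i)]
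\item $\cR$ is a bounded operator $C^j\to C^{j+1}$ that depends continuously on $W_1$, and $\cR[\psi](\pm1)=0$. Its norm is bounded in terms of $\|W_1\|_{C^{j+1}}$ and $\min W_1$. If $Z\in C^1$ and $\psi\in C^0$ satisfy $(WZ)'=W\psi$, then $\avg\psi=0$ and $Z=\cR[\psi]$.
\item Let $Z_1,Z_2\in C^1$ satisfy $Z_1'=c_1Z_1+c_2Z_2$ and $(WZ_2)'=Wc_3Z_1$, with $c_i\in C^0$. If $Z_1$ vanishes at an endpoint, or $Z_1$ and $Z_2$ have a common interior zero, then $Z_1\equiv Z_2\equiv0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x<1$, put $z=-1+s(1+x)$. Then
\[
  \frac{\cR[\psi](x)}{1+x}=\int_0^1s^2\,\frac{(1-z)^2W_1(z)}{(1-x)^2W_1(x)}\,\bigl(\psi(z)-\avg\psi\bigr)\,ds.
\]
There is a similar formula at the other endpoint, so $\cR[\psi]/(1-x^2)$ is controlled in $C^j$. The identity $\cR[\psi]'=\psi-\avg\psi-(W'/W)\cR[\psi]$ gives the extra derivative. The last claim in (i) follows by integration. In (ii), we have $|Z_2(x)|\le C\int_{-1}^x|Z_1|$ near $x=-1$, and similarly near $x=1$. Gronwall's inequality then gives uniqueness at an endpoint. In the interior the system is regular.
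\end{proof}

\subsection{Admissible solutions}

We call a solution \emph{admissible} if
\begin{equation}\label{eq:admissible}
  |a|<1,\qquad p>0,\qquad H<2\lambda b^2\qquad\text{on the closed interval }I,
\end{equation}
and there is a smooth function $y$ on $I$ with
\begin{equation}\label{eq:y}
  y>0,\qquad (Wy')'=WDy.
\end{equation}
These conditions are preserved by the rescalings above.

\begin{lemma}\label{lem:eigenfunction}
For an admissible solution, $Y$ is a constant multiple of $y$, and
\begin{equation}\label{eq:balance}
  \int_IWBy=\int_IWAy,\qquad \int_IWBy^2\le\int_IWAy^2.
\end{equation}
There is a function $U$ with $U'=y$ and $\cL U=-2\lambda U$. If $\int_Iv=1$, then every absolutely continuous function $\psi$ on $I$ satisfies
\begin{equation}\label{eq:poincare}
  \int_Iv\psi^2-\Bigl(\int_Iv\psi\Bigr)^2\le\frac1{2\lambda}\int_IvH\psi'^2.
\end{equation}
\end{lemma}

\begin{proof}
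By \eqref{eq:Y} and \eqref{eq:y}, $W(Y'y-Yy')$ is constant, and it vanishes at $x_\pm$. Integrating \eqref{eq:y} against $1$ and $y$ gives \eqref{eq:balance}. Equations \eqref{eq:P} and \eqref{eq:y} give $(Hy'+Py)'=-2\lambda y$, so we take $U=-(Hy'+Py)/(2\lambda)$.

Now $\int_IvU=0$ and $\int_s^{x_+}vU=(vHy)(s)/(2\lambda)$. The left side of \eqref{eq:poincare} equals the integral of $(\psi(z)-\psi(x))^2v(x)v(z)$ over $\{x<z\}$. By the Cauchy--Schwarz inequality,
\[
  (\psi(z)-\psi(x))^2\le(U(z)-U(x))\int_x^z\frac{\psi'(s)^2}{y(s)}\,ds.
\]
For fixed $s$, the integral of $(U(z)-U(x))v(x)v(z)$ over $\{x<s<z\}$ is $\int_s^{x_+}vU$. This proves \eqref{eq:poincare}.
\end{proof}

\subsection{The Koiso--Cao product}

The next lemma concerns the case $A\equiv B\equiv0$. For $k=2$ this is the product of the Koiso--Cao soliton with $N$.

\begin{lemma}\label{lem:moment}
On $[-1,1]$, suppose that $b=b_0+\tau x>0$ with $\tau=\pm1$, and that
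\[
  v=e^{-\varphi},\qquad\varphi''=b^{-2},\qquad (vH)'=-2xv,\qquad H(\pm1)=0.
\]
Then $\tau\int W\varphi'>0$, where $W=vH^2$.
\end{lemma}

\begin{proof}
By reflection we may assume $\tau=1$. Integration by parts and $H'=-2x+H\varphi'$ give
\[
  \int W\varphi'=2\int vHH'=-4\int xvH+2\int W\varphi'.
\]
Hence $\int W\varphi'=4\int xvH=4\int x^3v$. We also have $\int xv=0$.

The function $v$ is a multiple of $(b_0+x)e^{-cx}$ for some $c\in\RR$. Therefore $\log(v(x)/v(-x))=2\artanh(x/b_0)-2cx$ is strictly convex on $[0,1]$ and vanishes at $0$. Since $\int xv=0$, the difference $v(x)-v(-x)$ changes sign exactly once in $(0,1)$, from negative to positive, say at $x_1$. It follows that
\[
  \int_{-1}^1x^3v=\int_0^1x(x^2-x_1^2)\bigl(v(x)-v(-x)\bigr)\,dx>0.\qedhere
\]
\end{proof}

\section{Uniform estimates and compactness}\label{sec:estimates}

Until Proposition~\ref{prop:bounds}, we consider an admissible solution normalised by
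\[
  \lambda=\kappa=1,\qquad I=[0,\ell],\qquad \int_0^\ell v=1.
\]
The letters $c,C$ denote positive constants that depend only on $m$. In particular, they are independent of $k\ge2$. By \eqref{eq:H} and \eqref{eq:admissible}, $vH'$ is strictly decreasing. Thus
\begin{equation}\label{eq:vH}
  vH'\le2v(0),
\end{equation}
and $H'$ has a single zero $x_H$, at which $H$ attains its maximum.

\subsection{The metric functions on \texorpdfstring{$\Sigma$}{the base}}

\begin{lemma}\label{lem:base}
The following statements hold.
\begin{enumerate}[\upshape(i)]
\item There are no points $x_1<x_2$ with $a(x_1)<0<a(x_2)$.
\item $H\le kb$ and $k-1<\min\{b(0),b(\ell)\}\le b\le k+5$. In particular, $|q|\le1$ and $0<A\le\frac12$.
\item $P'\le-1$, $|P|\le2$, $\ell\le4$ and $B\le\varphi''\le B+1$.
\item $|H'|\le4$, $H\le8$ and $\varphi'(0)\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\vartheta=\artanh a$ and $\chi=\mu/(2bA)$, so that $\vartheta'=\chi-1/(2b)$. By \eqref{eq:kinematic} and \eqref{eq:mu},
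\[
  (W\chi)'=W\Bigl(\frac{Dq-A\varphi'}{2bA}+2a\chi^2\Bigr),\qquad
  \Bigl(\frac W{2b}\Bigr)'=\frac W{2b}\Bigl(\frac{2H'}H-\varphi'-q\Bigr).
\]
Subtracting gives
\begin{equation}\label{eq:artanh}
  (W\vartheta')'=W\Bigl[a\Bigl(\frac B{1-a^2}+2\chi^2\Bigr)-\frac{H'}{bH}\Bigr].
\end{equation}
Suppose (i) fails, and choose a zero $z\in(x_1,x_2)$ of $a$. If $z\le x_H$, take a point where $\vartheta|_{[0,z]}$ attains its negative minimum. There $W\vartheta'=0$, even if the point is $0$. By \eqref{eq:artanh}, $\vartheta'<0$ immediately to its right, which is impossible. If $z\ge x_H$, take a point where $\vartheta|_{[z,\ell]}$ attains its positive maximum. Now \eqref{eq:artanh} gives $\vartheta'<0$ immediately to its left, which is again impossible. This proves (i).

Since $HA\le H/(2b^2)<1$, equation \eqref{eq:P} gives $P'\le-1$. As $P$ runs from $2$ to $-2$, we obtain $|P|\le2$ and $\ell\le4$. By \eqref{eq:constants}, both endpoint values of $b$ lie in $(k-1,k+1)$. The bounds on $b$ follow from (i) and $|a|<1$. By \eqref{eq:H} and \eqref{eq:b},
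\[
  \cL\log(H/b)=2(H-kb)/b^2,
\]
so $H/b\le k$ at the maximum of $H/b$. The bounds on $\varphi''$ follow from \eqref{eq:phi}. This proves (ii) and (iii).

If $H\varphi'>2$ at some point, then $H'=P+H\varphi'>0$ there. As $\varphi$ is convex, both inequalities persist to the right, contradicting $H(\ell)=0$. Likewise $H\varphi'<-2$ would persist to the left. Thus $|H'|\le4$, and so $H\le8$. Finally, \eqref{eq:H} reads $H''=\varphi'H'+H/b^2-2$. If $\varphi'(0)>1$, then $H''>0$ wherever $H'\ge2$. This would force $H'\ge2$ on all of $I$.
\end{proof}

\subsection{The warping function}

Set
\[
  \delta=f(0)^2,\qquad S(x)=\int_0^xv,\qquad F=vHp.
\]
By \eqref{eq:constants}, $\delta<1$. Equation \eqref{eq:f} and the definition of $P$ give
\begin{equation}\label{eq:flux}
  F(x)=\int_0^xv(f^{-2}-1)=\int_x^\ell v(1-f^{-2}),\qquad (vH)(x)=\int_0^xvP=-\int_x^\ell vP.
\end{equation}

\begin{lemma}\label{lem:layer}
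We have $p\le1/(\delta P)$ where $P>0$, and $p\le1/|P|$ where $P<0$. Moreover, $f(x)^2\ge x/5$ on $I$. With $x_0=\delta/(4m)$, we have $x_0<\ell$ and
\[
  P\ge1,\qquad f^2\le\tfrac43\delta,\qquad v\ge\tfrac13v(0)\qquad\text{on }[0,x_0].
\]
\end{lemma}

\begin{proof}
Since $f$ increases and $P$ decreases, \eqref{eq:flux} gives
\[
  F\le S/\delta,\qquad F\le1-S,\qquad vH\ge PS,\qquad vH\ge-P(1-S).
\]
These imply the bounds on $p$. Similarly, $F\ge(f^{-2}-1)S$ and $vH\le2S$. Together with $p>0$, this gives $(f^2)'\ge1-f^2$. Hence $f^2\ge1-e^{-x}\ge x/5$ for $x\le4$.

On the initial interval where $P\ge1$, we have $p\le1/\delta$ and $H\le4x$. There \eqref{eq:P} gives $P\ge2-2x-2mx^2/\delta^2$, which exceeds $1$ for $x\le x_0$. So this interval contains $[0,x_0]$. On $[0,x_0]$ we obtain $f^2\le\delta e^{1/(2m)}\le\frac43\delta$. By Lemma~\ref{lem:base}, we also have
\[
  \varphi-\varphi(0)\le x_0+\tfrac12(m/\delta^2+1)x_0^2\le1.\qedhere
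\]
\end{proof}

\subsection{Non-collapsing}

We next show that the Hopf circles cannot be short everywhere. The proof uses the eigenvalue condition.

\begin{lemma}\label{lem:noncollapse}
We have $H(x_H)\ge c$ and $|\varphi'(x_H)|\le C$.
\end{lemma}

\begin{proof}
The second bound follows from the first, since $H\varphi'=-P$ at $x_H$. Recall that $\varphi'=Y-q-mp$. By Lemma~\ref{lem:eigenfunction}, either $Y\le0$ or $Y>0$ throughout $I$.

Suppose first that $Y\le0$, so that $\varphi'\le1$. On the terminal interval where $P\le-1$, we have $p\le1$ and $P'\ge-2-8m$. This interval therefore has length at least $1/(2+8m)$. On it, $H'=P+H\varphi'\le H-1$. Hence $\max H\ge c$.

Suppose next that $Y>0$ and $\delta\ge\frac12$. Then $p(0)\le1$, so $\varphi'\ge\varphi'(0)\ge-1-m$. Thus $H'\ge1-(m+1)H$ on $[0,x_0]$, where $x_0\ge1/(8m)$. Again $\max H\ge c$.

It remains to treat $Y>0$ and $\delta<\frac12$. We may assume $\max H\le1/144$. By \eqref{eq:flux} and Lemma~\ref{lem:layer},
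\begin{equation}\label{eq:flux-lower}
  \max F\ge F(x_0)\ge\frac\delta{4m}\cdot\frac{v(0)}3\Bigl(\frac3{4\delta}-1\Bigr)\ge c\,v(0).
\end{equation}
Let $w=v\sqrt H$ and $w_*=\max w$, so that $w\,dt=v\,dx=dS$. By \eqref{eq:shape}, $\partial_t^2\log w=\partial_t\xi\le-1$. Comparison with a Gaussian gives $1\le\sqrt{2\pi}\,w_*$. Integrating $w\,\partial_tw$ up to the maximum of $w$ gives $w_*^2/2\le\sup\partial_tw$. Hence $\sup\partial_tw\ge w_*/6$. On the other hand, $-\varphi'\le1+mp$, so \eqref{eq:vH} and \eqref{eq:flux-lower} give
\[
  \partial_tw=-vH\varphi'+\tfrac12vH'\le w\sqrt H+mF+v(0)\le\frac{w_*}{12}+C\max F.
\]
Therefore $\max F\ge cw_*$.

As $dF/dS=f^{-2}-1$ is decreasing, $F$ is a nonnegative concave function of $S\in[0,1]$. Hence $F\ge\frac1{16}\max F$ on the set $E=\{\frac1{16}\le S\le\frac{15}{16}\}$. Since $HB=m(F/w)^2$, we conclude that
\begin{equation}\label{eq:kinetic}
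  HB\ge c\qquad\text{on }E.
\end{equation}

Put $Z=\partial_tU=\sqrt H\,y$, and scale $y$ so that $\int Z^2\,dS=1$. Differentiating $\cL U=-2U$ in $t$ gives $\cL Z=-(2+\partial_t\xi)Z$. Thus
\[
  \int(\partial_tZ)^2\,dS=\int(2+\partial_t\xi)Z^2\,dS\le1.
\]
There are no boundary terms, since $\partial_tZ$ is bounded and $wZ$ vanishes at both ends. By \eqref{eq:poincare}, $\int Z\,dS\ge1/\sqrt2$. The complement of $E$ has measure $1/8$, so it contributes at most $1/\sqrt8$ to this integral. Hence $\int_EZ\,dS\ge1/\sqrt8$, and so $\int_EZ^2\,dS\ge1/8$. Now \eqref{eq:kinetic} and \eqref{eq:balance} give
\[
  \frac c8\le\int HBZ^2\,dS=\int WBy^2\le\int WAy^2=\int HAZ^2\,dS\le\tfrac12\max H.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:delta}
We have $\delta\ge c$.
\end{lemma}

\begin{proof}
Since $H\le4x$, Lemma~\ref{lem:noncollapse} gives $x_H\ge c$. We may therefore assume $x_0<x_H$. Let $x\in[x_0,x_H]$. Then $\varphi'(x)\le\varphi'(x_H)\le C$. Using $\varphi''\ge mp^2$ and $sp^2\ge p-1/(4s)$, we find
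\begin{align*}
  \varphi(x)-\varphi(0)&=x\varphi'(x)-\int_0^xs\varphi''(s)\,ds\\
  &\le C-m\log\frac{f(x)}{f(x_0)}+\frac m4\log\frac x{x_0}
  \le C-\frac m4\log\frac x\delta.
\end{align*}
The last step uses $f(x)^2\ge x/5$ and $f(x_0)^2\le\frac43\delta$. As $\delta/x\le4m$ and $m\ge2$, \eqref{eq:vH} now gives $H'(x)\le C\sqrt{\delta/x}$. Integrating, we obtain $c\le H(x_H)\le4x_0+C\sqrt\delta$.
\end{proof}

\begin{proposition}\label{prop:bounds}
For centred admissible solutions with $k\ge2$, we have
\[
  c\le\lambda\le2,\qquad k-1\le\lambda b\le k+5,\qquad W_1:=W/(1-x^2)^2\ge c.
\]
If $\max y=1$, then $H,\varphi,W_1,q,A,p,\mu,\nu,y$ are bounded in each $C^j([-1,1])$ by constants depending only on $m$ and $j$.
\end{proposition}

\begin{proof}
We first keep the normalisation $\lambda=1$. Since $v$ is log-concave, it is at most $v(x)$ on one side of any point $x$. Thus $\min\{S,1-S\}\le4v$, and so $Hp=F/v\le4/\delta\le C$.

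Let $x_P$ be the zero of $P$, where $vH$ attains its maximum. Convexity of $\varphi$ and Lemma~\ref{lem:noncollapse} give $v(x_P)\le Cv(x_H)$, and hence $H(x_P)\ge c$. As $|H'|\le4$, the function $H$ is bounded below within a definite distance of $x_P$. So $p\le C$ there. Elsewhere $|P|\ge c$, because $P'\le-1$, and then $p\le C$ by Lemma~\ref{lem:layer}. It follows that $\varphi''$, $|\varphi'|$ and $|P'|$ are at most $C$. Also $c\le x_0<\ell\le4$.

Now centre the solution. Then $\lambda=\ell/2$, and the bounds on $\lambda$ and $b$ follow. The function $v$ is bounded above and below, and $P$ decreases from $2$ to $-2$ with bounded slope. Since $vH=\int_{-1}^xvP=-\int_x^1vP$, we get $c\le H/(1-x^2)\le C$.

Suppose $H,q,A,p$ are bounded in $C^j$, as we have shown for $j=0$. By \eqref{eq:phi}, \eqref{eq:P} and the last formula for $vH$, the functions $\varphi',P,H,W_1$ are bounded in $C^{j+1}$. Lemma~\ref{lem:singular}, applied to \eqref{eq:mu} and \eqref{eq:nu}, bounds $\mu,\nu$ in $C^{j+1}$. Then \eqref{eq:kinematic} bounds $q,A,p$ in $C^{j+1}$. The bounds on $y$ follow from $y'=\cR[Dy]$.
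\end{proof}

\subsection{Limits of admissible solutions}

By Proposition~\ref{prop:bounds}, every sequence of centred admissible solutions has a subsequence along which $\lambda$ converges and the listed functions converge smoothly. We suppress the sequence index. The limit of $y$ is nonnegative, has maximum one, and solves $(Wy')'=WDy$. It is positive by Lemma~\ref{lem:singular}(ii), applied to $(y,y')$.

We will use the following observation twice. Write $p_*=\max p$. By \eqref{eq:nu} and \eqref{eq:kinematic},
\[
  \frac\nu{p_*}=\cR\Bigl[\frac p{p_*}(D+p\varphi')\Bigr],\qquad \Bigl(\frac p{p_*}\Bigr)'=\frac\nu{p_*}-\frac{p^2}{p_*}.
\]
Consequently, with all limits uniform,
\begin{equation}\label{eq:small-p}
  \text{if }p\to0\text{ and }A\to0,\quad\text{then}\quad p/p_*\to1\text{ and }\nu/p\to0.
\end{equation}

\begin{proposition}\label{prop:compact}
For each $k_0\ge2$, the set of centred admissible solutions with $2\le k\le k_0$ is compact in $C^\infty([-1,1])$.
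\end{proposition}

\begin{proof}
A subsequential limit is a solution satisfying \eqref{eq:y}, $|a|\le1$ and $p\ge0$. We must verify \eqref{eq:admissible}.

Suppose $p\equiv0$ in the limit. Then \eqref{eq:balance} gives $A\equiv0$. So $a\equiv\pm1$, and \eqref{eq:P} gives $P=-2x$. By Lemma~\ref{lem:moment}, the limit has $\int W\varphi'\ne0$. Along the sequence, \eqref{eq:balance} gives $\int W|D|=O(p_*^2)$. Integrating \eqref{eq:nu}, we find
\[
  \int W\varphi'\Bigl(\frac p{p_*}\Bigr)^2=-\frac1{p_*^2}\int WDp=O(p_*).
\]
By \eqref{eq:small-p}, the limit has $\int W\varphi'=0$, a contradiction.

Thus $p\not\equiv0$. At an interior zero of $p$ we would have $\nu=p'=0$. Lemma~\ref{lem:singular}(ii), applied to $(p,\nu)$, shows that $p>0$ on $[-1,1]$.

Suppose $|a(x_1)|=1$ at some $x_1\in[-1,1]$, so that $A(x_1)=0$. Then $\mu(x_1)=0$. At an interior point this follows from $a'(x_1)=0$, and at an endpoint from Lemma~\ref{lem:singular}(i). At $x_1$ we have $Dq-A\varphi'=Bq$, which is nonzero and has the sign of $a$. By \eqref{eq:mu}, $a\mu$ has the sign of $x-x_1$ near $x_1$. Then $(bA)'=-a\mu$ makes $A$ negative near $x_1$, which is impossible. Hence $|a|<1$.

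Finally, rescale to $\lambda=1$. The inequalities $H\le kb$ and $b\ge\min b(x_\pm)$ pass to the limit. By \eqref{eq:constants} and $|a|<1$, we have $b>k-1\ge k/2$. Thus $H<2b^2$.
\end{proof}

\begin{proposition}\label{prop:large-k}
Along any sequence of centred admissible solutions with $k\to\infty$,
\[
  \Bigl(\frac\mu A,\ \frac\nu p,\ \frac{y'}{A(0)y},\ H,\ \frac{b(0)}k,\ \frac{B(0)}{A(0)}\Bigr)
  \longrightarrow(0,\,0,\,0,\,1-x^2,\,1,\,1)
\]
uniformly on $[-1,1]$.
\end{proposition}

\begin{proof}
It suffices to consider convergent subsequences. Since $\min b\to\infty$, we have $q,A\to0$, and \eqref{eq:balance} gives $p\to0$. Hence $D,\varphi''\to0$ and $y\to1$. Equation \eqref{eq:P} gives $\lambda\to1$ and $P\to-2x$. The limit of $\varphi$ is linear, and $\int vP=0$ forces it to vanish. So $H\to1-x^2$. Also $b/k\to1$ by Proposition~\ref{prop:bounds}, and $\nu/p\to0$ by \eqref{eq:small-p}.

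Put $A_*=\max A$. By \eqref{eq:balance} and \eqref{eq:small-p}, $D/A_*$ is bounded. Therefore $\mu/A_*=\cR[(Dq-A\varphi')/A_*]\to0$. From $(bA)'=-a\mu$ and $b/k\to1$, we get $A/A_*\to1$, and hence $\mu/A\to0$. Now \eqref{eq:balance} gives $B(0)/A(0)\to1$. Thus $D/A(0)\to0$, and $y'/A(0)=\cR[Dy/A(0)]\to0$.
\end{proof}

\section{The fixed-point problem}\label{sec:degree}

We write the admissible solutions as fixed points of a map depending on $\varepsilon=1/k$. The unknowns are the six quantities in Proposition~\ref{prop:large-k}, together with $\tau=a(0)$. In these variables the map extends continuously to $\varepsilon=0$ and to $\tau=\pm1$.

\subsection{The map}

Let $\mathcal X=C([-1,1])^4\times\RR^2$. Take
\[
  0\le\varepsilon\le\tfrac12,\qquad \mathbf z=(\eta,\gamma,\zeta,H,\alpha,r)\in\mathcal X,\qquad \alpha,r>0,\qquad -1\le\tau\le1.
\]
First solve
\begin{equation}\label{eq:map-b}
  \beta'=\varepsilon a,\qquad a'=-\frac{\varepsilon(1-a^2)(1-\eta)}{2\beta},\qquad \beta(0)=\alpha,\qquad a(0)=\tau,
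\end{equation}
and
\begin{equation}\label{eq:map-p}
  p'=p(\gamma-p),\qquad p(0)=\sqrt{rA_0/m},\qquad\text{where }A_0=\frac{\varepsilon^2(1-\tau^2)}{2\alpha^2}.
\end{equation}
Then set
\begin{gather*}
  q=\frac{\varepsilon a}\beta,\qquad \hat A=\exp\Bigl(-\int_0^xq(1+\eta)\Bigr),\qquad \hat p=\exp\Bigl(\int_0^x(\gamma-p)\Bigr),\\
  \hat D=r\hat p^2-\hat A,\qquad D=A_0\hat D,\qquad
  \lambda=1-\frac14\int_{-1}^1HD,\qquad P=2-\int_{-1}^x(2\lambda+HD).
\end{gather*}
Let $\mathcal D$ be the set of $(\varepsilon,\mathbf z,\tau)$ for which the solutions of \eqref{eq:map-b} and \eqref{eq:map-p} exist on $[-1,1]$, and
\[
  \beta>0,\qquad\lambda>0,\qquad P'<0,\qquad \varepsilon^2H<2\lambda\beta^2\qquad\text{on }[-1,1].
\]
This set is relatively open in $[0,\frac12]\times\mathcal X\times[-1,1]$.

On $\mathcal D$, the function $P$ decreases from $2$ to $-2$ and has a single zero $x_P$. There is a unique $\varphi$ with
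\[
  \varphi''=D+\varepsilon^2/\beta^2,\qquad\varphi(0)=0,\qquad\int_{-1}^1e^{-\varphi}P=0.
\]
Indeed, if $\varphi_0$ satisfies the first two conditions, then $s\mapsto\int e^{-\varphi_0-s(x-x_P)}P$ has positive derivative and tends to $\pm\infty$ as $s\to\pm\infty$. This also shows that $\varphi$ depends continuously on the data. Put
\[
  H^\sharp=e^\varphi\int_{-1}^xe^{-\varphi}P,\qquad W=e^{-\varphi}(H^\sharp)^2.
\]
Then $H^\sharp/(1-x^2)$ is positive and $C^1$, and $(H^\sharp)'(\pm1)=\mp2$. Using this weight in $\avg{\,\cdot\,}$ and $\cR$, define
\begin{equation}\label{eq:map}
\begin{aligned}
  \eta^\sharp&=\hat A^{-1}\cR[\hat Dq-\hat A\varphi'],&\qquad
  \alpha^\sharp&=\alpha+1-\lambda\beta(-1)-\varepsilon a(-1),\\
  \gamma^\sharp&=\hat p^{-1}\cR[\hat p(D+p\varphi')],&
  r^\sharp&=r-\avg{\hat D-A_0\zeta^2},\\
  \zeta^\sharp&=\cR[\hat D-A_0\zeta^2],&
  G&=\avg{\hat A\varphi'-\hat Dq}.
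\end{aligned}
\end{equation}
Write $\mathbf z^\sharp=(\eta^\sharp,\gamma^\sharp,\zeta^\sharp,H^\sharp,\alpha^\sharp,r^\sharp)$ and
\[
  \cT_\varepsilon(\mathbf z,\tau)=(\mathbf z^\sharp,\tau-G).
\]
By Lemma~\ref{lem:singular}, $\cT$ is continuous on $\mathcal D$, and its four function components are locally bounded in $C^1$. Hence $\cT$ is locally compact: each point has a neighbourhood with relatively compact image.

\begin{proposition}\label{prop:fixed-points}
For $0<\varepsilon\le\frac12$, the fixed points of $\cT_\varepsilon$ with $|\tau|<1$ correspond to the centred admissible solutions with $k=1/\varepsilon$, through
\begin{equation}\label{eq:coordinates}
  (\mathbf z,\tau)=\Bigl(\frac\mu A,\ \frac\nu p,\ \frac{y'}{A(0)y},\ H,\ \frac{b(0)}k,\ \frac{B(0)}{A(0)},\ a(0)\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
Let $(\mathbf z,\tau)$ be a fixed point with $|\tau|<1$. If $\eta,\gamma,\zeta,H$ are $C^j$, then their images are $C^{j+1}$ by Lemma~\ref{lem:singular}. So all the functions are smooth. Set
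\[
  b=\beta/\varepsilon,\qquad f=\exp\int_0^xp,\qquad u=\varphi+\log b+m\log f,\qquad y=\exp\Bigl(A_0\int_0^x\zeta\Bigr).
\]
Uniqueness in \eqref{eq:map-b} and \eqref{eq:map-p} gives $|a|<1$ and $p>0$. Comparison with \eqref{eq:kinematic} gives
\[
  \mu=A\eta,\qquad\nu=p\gamma,\qquad A=A_0\hat A,\qquad B=rA_0\hat p^2.
\]
Since $H=H^\sharp$, the notation agrees with \eqref{eq:notation}, and \eqref{eq:boundary}, \eqref{eq:phi} and \eqref{eq:P} hold.

The equations $G=0$ and $\eta=\eta^\sharp$ give \eqref{eq:mu}. The equations $r=r^\sharp$ and $\zeta=\zeta^\sharp$ give $(Wy'/y)'=W(D-(y'/y)^2)$, which is \eqref{eq:y}. The equation $\gamma=\gamma^\sharp$ gives
\[
  (W\nu)'=Wp(D+p\varphi')-\omega W
\]
for some constant $\omega$. In place of \eqref{eq:Y}, we obtain $(WY')'=WDY-m\omega W$. Multiply by $y$, integrate by parts twice, and use \eqref{eq:y}. This gives $\omega\int Wy=0$, so \eqref{eq:nu} holds.

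By Lemma~\ref{lem:differentiated}, we have a solution with $\kappa>0$. Its parameter is $k=1/\varepsilon$, by \eqref{eq:constants} and $\alpha=\alpha^\sharp$. The definition of $\mathcal D$ gives $H<2\lambda b^2$, so the solution is admissible.

Conversely, start with a centred admissible solution and define $(\mathbf z,\tau)$ by \eqref{eq:coordinates}. By \eqref{eq:kinematic}, \eqref{eq:P} and \eqref{eq:phi}, the construction recovers $b,p,\lambda,P,\varphi$ and $H$. We have $P'<0$ by Lemma~\ref{lem:base}, so the point lies in $\mathcal D$. It is fixed by \eqref{eq:mu}, \eqref{eq:nu}, \eqref{eq:constants}, \eqref{eq:y} and Lemma~\ref{lem:singular}(i).
\end{proof}

\begin{lemma}\label{lem:sign}
If $\varepsilon>0$, $\tau=\pm1$ and $\mathbf z=\mathbf z^\sharp$, then $\tau G>0$.
\end{lemma}

\begin{proof}
Here $a\equiv\tau$, $A_0=0$ and $p\equiv D\equiv0$. Thus $\gamma=\gamma^\sharp=0$ and $\hat p=1$. Also $P=-2x$ and $\varphi''=b^{-2}=-q'$, where $b=\beta/\varepsilon$. So $\varphi'+q$ is constant. The equation $r=r^\sharp$ gives $\avg{\hat A}=r$. Therefore
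\[
  G=\avg{\hat A(\varphi'+q)}-r\avg q=r\avg{\varphi'},
\]
and Lemma~\ref{lem:moment} applies.
\end{proof}

\subsection{Computation of the index}

We use the Leray--Schauder fixed-point index \cite[\S12]{GranasDugundji}. It is defined for a continuous, locally compact map from an open subset of a Banach space into that space, provided the fixed-point set is compact. It is unchanged on restricting to a smaller neighbourhood of the fixed points, and it is zero if there are none. A constant map with value in the domain has index one. Finally, consider a continuous, locally compact family defined on a relatively open subset of the product of a compact interval with the Banach space. If its total fixed-point set is compact, then the index is independent of the parameter.

\begin{theorem}\label{thm:existence}
For every $k\ge2$ there is an admissible solution.
\end{theorem}

\begin{proof}
Restrict $\cT$ to $\mathcal D\cap\{|\tau|<1\}$. By Propositions~\ref{prop:compact} and~\ref{prop:fixed-points}, its fixed-point set over any compact subinterval of $(0,\frac12]$ is compact. So the index of $\cT_\varepsilon$ is defined and independent of $\varepsilon\in(0,\frac12]$. We show that it equals one.

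Let $\mathcal B\subset\mathcal X$ be a small open ball about $\mathbf z_0=(0,0,0,1-x^2,1,1)$. If $\varepsilon_0>0$ is small, then $[0,\varepsilon_0]\times\overline{\mathcal B}\times[-1,1]$ lies in $\mathcal D$ and has relatively compact image under $\cT$.

At $\varepsilon=0$ we have $\beta=\alpha$, $\hat A=1$, $q=p=D=\varphi=0$ and $\lambda=1$. Hence
\begin{equation}\label{eq:limit-map}
  \mathbf z^\sharp=\bigl(0,\ 0,\ \cR[r\hat p^2],\ 1-x^2,\ 1,\ 1+r-r\avg{\hat p^2}\bigr),\qquad \hat p=\exp\int_0^x\gamma.
\end{equation}
Thus $\mathbf z=\mathbf z^\sharp$ only for $\mathbf z=\mathbf z_0$. By compactness, we may decrease $\varepsilon_0$ so that
\begin{equation}\label{eq:no-boundary}
  \mathbf z\ne\mathbf z^\sharp\qquad\text{on }[0,\varepsilon_0]\times\partial\mathcal B\times[-1,1].
\end{equation}
By Proposition~\ref{prop:large-k}, we may also assume that every fixed point of $\cT_{\varepsilon_0}$ with $|\tau|<1$ lies in $\mathcal O=\mathcal B\times(-1,1)$. It remains to compute the index on $\mathcal O$. We use three compact homotopies without fixed points on $\partial\mathcal O$.

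First keep $\varepsilon=\varepsilon_0$, and consider $(\mathbf z,\tau)\mapsto(\mathbf z^\sharp,(1-s)(\tau-G))$ for $0\le s\le1$. A fixed point satisfies $\mathbf z=\mathbf z^\sharp$ and $s\tau+(1-s)G=0$. By \eqref{eq:no-boundary} and Lemma~\ref{lem:sign}, it cannot lie on $\partial\mathcal O$. Next, decrease $\varepsilon$ to zero in the map $(\mathbf z,\tau)\mapsto(\mathbf z^\sharp,0)$, using \eqref{eq:no-boundary} again. Finally, replace $\gamma$ by $(1-s)\gamma$ in \eqref{eq:limit-map}. The only fixed point remains $(\mathbf z_0,0)$, and at $s=1$ the map is constant. The index is therefore one.
\end{proof}

\section{The geometry of the soliton}\label{sec:identification}

Theorem~\ref{thm:existence} with $k=2$ gives a soliton on $M$. We now show that it is not Einstein and determine its holonomy.

\subsection{The soliton potential}

\begin{proposition}\label{prop:non-einstein}
The potential of an admissible solution is nonconstant.
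\end{proposition}

\begin{proof}
Suppose a centred admissible solution has $Y\equiv0$.

\emph{Step 1: the solution has the L\"u--Page--Pope form.} Put $\Xi=pq+A$. We have $\mu=-m\nu$ and $\varphi'=-q-mp$, so $D+p\varphi'=-\Xi$. By \eqref{eq:kinematic}, $\Xi'=-(p+q)\Xi+q\nu+(p-q)\mu$. With \eqref{eq:nu}, this gives
\begin{equation}\label{eq:Xi}
  (W\nu)'=-Wp\,\Xi,\qquad (bf\Xi)'=bf\bigl((m+1)q-mp\bigr)\nu.
\end{equation}
In particular, $\int Wp\,\Xi=0$.

By Lemma~\ref{lem:base}(i), there is $x_b\in[-1,1]$ with $a\ge0$ on $[-1,x_b)$ and $a\le0$ on $(x_b,1]$. We have $\Xi>0$ wherever $a\ge0$, and $(m+1)q-mp<0$ on $(x_b,1]$. Suppose $\Xi(-1)>0$. Then $\Xi>0$ on $[-1,x_b]$. As long as $\Xi$ stays positive, \eqref{eq:Xi} gives $\nu<0$, so $bf\Xi$ increases beyond $x_b$. Thus $\Xi>0$ everywhere, which is impossible. If $\Xi(-1)<0$, then $x_b=-1$, and the same argument gives $\Xi<0$ everywhere. Hence $\Xi(-1)=0$, and Lemma~\ref{lem:singular}(ii) gives $\Xi\equiv\nu\equiv\mu\equiv0$.

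It follows that $f$ is a positive multiple of $X=x+\sigma$ for some $\sigma>1$, so $p=1/X$. Also $bA$ is a positive constant, and $\Xi=0$ reads $a=-bAX$. Thus $b$ is a positive multiple of $\rho-X^2$ for some constant $\rho$, and $v$ is a positive multiple of $X^m(\rho-X^2)$. Since $D+p\varphi'=0$, we obtain
\begin{equation}\label{eq:vD}
  \varphi'=-XD,\qquad vD=\frac{v'}X=c_0X^{m-2}\Bigl(\frac{m\rho}{m+2}-X^2\Bigr),\qquad c_0>0.
\end{equation}

\emph{Step 2: a first moment.} By \eqref{eq:f}, the function $XP-H+\lambda X^2$ is constant. Evaluating at $x=\pm1$ shows that $\lambda=1$ and that the constant is $\sigma^2-1$. Define $\Gamma=-2x-P$. This identity and \eqref{eq:P} give
\[
  H+X\Gamma=1-x^2,\qquad\Gamma'=HD,\qquad\Gamma(\pm1)=0.
\]
Consequently
\begin{equation}\label{eq:Gamma}
  (v\Gamma)'=vD(H+X\Gamma)=(1-x^2)vD,\qquad\int_{-1}^1(1-x^2)vD=0.
\end{equation}
By \eqref{eq:vD} and \eqref{eq:Gamma}, $D$ changes sign exactly once, from positive to negative. Hence $\Gamma>0$ on $(-1,1)$.

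For $0<x<1$, the sum $K(x)=(vD)(x)+(vD)(-x)$ has the sign of
\[
  \frac{m\rho}{m+2}-\sigma^2-x^2-2\sigma x\,\frac{(\sigma+x)^{m-2}-(\sigma-x)^{m-2}}{(\sigma+x)^{m-2}+(\sigma-x)^{m-2}}.
\]
This expression is strictly decreasing because $m\ge2$. By \eqref{eq:Gamma}, $\int_0^1(1-x^2)K=0$. So $K$ changes sign exactly once, from positive to negative, say at $x_1$. Integration by parts now gives
\begin{equation}\label{eq:first-moment}
  \int_{-1}^1xv\Gamma=\frac12\int_0^1(1-x^2)^2K=\frac12\int_0^1(1-x^2)(x_1^2-x^2)K>0.
\end{equation}

\emph{Step 3: the eigenvalue condition fails.} Let $U$ be as in Lemma~\ref{lem:eigenfunction}. The operator $\cL$ is symmetric for the measure $v\,dx$, and $(\cL+2)x=-\Gamma$. Therefore
\begin{equation}\label{eq:orthogonal}
  \int_{-1}^1v\Gamma U=0.
\end{equation}
The function $Wy'$ vanishes at both ends, and its derivative has the sign of $D$. So $y'\ge0$, and $U$ is increasing and convex. Let $x_U\in(-1,1)$ be its zero, and set $V=vHy$. Then $V'=-2vU>0$ on $[-1,x_U)$. At $x_U$ we have $Hy'+Py=0$, and so
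\[
  -(PV)(x_U)=(Wy')(x_U)=\int_{-1}^{x_U}V\Gamma'=(V\Gamma)(x_U)-\int_{-1}^{x_U}V'\Gamma<(V\Gamma)(x_U).
\]
As $-P=2x+\Gamma$, this says that $x_U<0$. Convexity gives $U\ge y(x_U)(x-x_U)$. With \eqref{eq:first-moment}, we conclude that
\[
  \int_{-1}^1v\Gamma U\ge y(x_U)\int_{-1}^1(x-x_U)v\Gamma>0,
\]
contradicting \eqref{eq:orthogonal}.
\end{proof}

\subsection{Geometric consequences}

As in \cite{ButtsworthWood}, we use analyticity to extend a pointwise curvature condition to a dense set.

\begin{proposition}\label{prop:holonomy}
Let $g$ be the metric \eqref{eq:metric} of an admissible solution with $k=2$. Every nonempty connected open subset of $M$ has restricted holonomy group $\mathsf{SO}(m+4)$.
\end{proposition}

\begin{proof}
On the regular part of $\Sigma$, the Hessian of $f$ has eigenvalues
\[
  \partial_t^2f,\qquad L_0\,\partial_tf,\qquad L_1\,\partial_tf,\qquad L_1\,\partial_tf.
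\]
None of these functions vanishes identically. Indeed, $\partial_tf=\sqrt H f'$ is positive in the interior and zero at both ends, and $H$ is nonconstant. If $b$ were constant, then $\mu=A>0$, whereas $\mu(x_\pm)=0$ by Lemma~\ref{lem:singular}(i). Solutions of \eqref{eq:shape} are real analytic in $t$. Hence the Hessian of $f$ on $\Sigma$ is invertible on a dense subset.

Every nonempty open subset of $M$ contains a point over this dense subset. At such a point, let $E_1$ be tangent to $\Sigma$ and $E_2$ tangent to $N$. By the warped product curvature formulas \cite[Proposition~7.42]{ONeill}, the endomorphism $R(E_1,E_2)$ is, up to sign,
\[
  f^{-1}(\nabla_{E_1}\nabla f)\wedge E_2.
\]
The holonomy algebra contains all curvature endomorphisms, so it contains $T\Sigma\wedge TN$. Brackets of elements of this space span $\Lambda^2T\Sigma\oplus\Lambda^2TN$. Thus the holonomy algebra is $\mathfrak{so}(m+4)$.
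\end{proof}

\begin{proof}[Proof of the Main Theorem]
Theorem~\ref{thm:existence} gives an admissible solution with $k=2$. Multiply $f$ by a constant so that $\kappa$ equals the Einstein constant of $g_N$. By Propositions~\ref{prop:smooth} and~\ref{prop:ode}, \eqref{eq:metric} defines a smooth pair $(g,u)$ on $M$ satisfying \eqref{eq:soliton} on a dense set, and hence everywhere.

If $g$ were Einstein, then $\Delta u$ would be constant, and so $u$ would be constant on the compact manifold $M$. Proposition~\ref{prop:non-einstein} excludes this. Proposition~\ref{prop:holonomy} gives the holonomy. The group $\mathsf{SO}(m+4)$ acts irreducibly and preserves no complex structure, so $g$ is locally irreducible and nowhere locally K\"ahler.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dimensions}]
Take $N$ to be the round sphere $S^{n-4}$. Then $M$ is simply-connected, and $\mathsf U(2)\times\mathsf{SO}(n-3)$ acts isometrically with cohomogeneity one. If $n\ge7$, every class in $H^2(M;\RR)$ is pulled back from $\Sigma$ and has zero cube. So $M$ has no K\"ahler metric.

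For every $j\ge6$, the connected sum $N_j$ of $j$ copies of $S^2\times S^3$ has an Einstein metric of positive scalar curvature \cite{Kollar}. For $n=9$, take $N=N_j$. For $n\ge11$, take the Einstein product $N=N_j\times S^{n-9}$. The resulting manifolds $M$ are simply-connected, and their second Betti numbers tend to infinity with $j$.
\end{proof}

\end{document}
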